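# The lifespan of small solutions of the compressible Euler equations in two space dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

For the isentropic Euler equations in the plane, with smooth compactly supported data of size $\varepsilon$, we show that the lifespan is asymptotic to $\bar\tau^2\varepsilon^{-2}$, where $\bar\tau$ is the blowup time of an explicit Burgers equation. The data need have no symmetry, and may carry vorticity of size $\varepsilon$. The proof rests on an energy inequality for sound waves which uses no bound on the spatial derivatives of the vorticity.

## Résumé

Pour les équations d'Euler isentropiques dans le plan, à données régulières de taille $\varepsilon$ et à support compact, nous montrons que le temps de vie est équivalent à $\bar\tau^2\varepsilon^{-2}$, où $\bar\tau$ est le temps d'explosion d'une équation de Burgers explicite. Aucune hypothèse de symétrie ou d'irrotationnalité n'est faite.

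## Introduction

This paper is about the Euler equations of a polytropic gas in $\mathbf R^{2+1}$,

$$\partial_t\rho+\operatorname{div}(\rho v)=0,\quad \partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla(\rho^\gamma/\gamma)=0,\qquad\gamma>1,\tag{0.1}$$

with data

$$\rho(0,x)=1+\varepsilon\rho^0(x),\quad v(0,x)=\varepsilon v^0(x),$$

where $\rho^0,v^0$ are $C^\infty$ and vanish for $|x|\ge M$. Let $T_\varepsilon$ be the lifespan of the smooth solution with $\rho>0$. We write

$$x=r(\cos\theta,\sin\theta),\quad\sigma=r-t,\quad\tau=\varepsilon t^{1/2},\quad\omega=\operatorname{curl}v.$$

Linearization at rest gives the wave equation for the density, with data $(\rho^0,-\operatorname{div}v^0)$. If $\rho^{lin}$ is its solution, then $r^{1/2}\rho^{lin}$ converges as $r\to\infty$, uniformly for bounded $\sigma$, to a profile $R(\sigma,\theta)$. This profile vanishes for $\sigma\ge M$ and is a symbol of order $-1/2$ in $\sigma$ ([9, Section 6.2]). Formally, the outgoing pulse then obeys

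$$\partial_\tau V+(\gamma+1)V\partial_\sigma V=0,\qquad V(\sigma,\theta,0)=R(\sigma,\theta),\tag{0.2}$$

whose solution blows up at

$$\bar\tau=\big((\gamma+1)\max(-\partial_\sigma R)\big)^{-1}.\tag{0.3}$$

One has $\bar\tau=\infty$ exactly when $\rho^0=\operatorname{div}v^0=0$.

When $\omega=0$, (0.1) is a quasilinear wave equation for the potential. For such equations, Hörmander [9] proved that the Burgers time is an asymptotic lower bound for the lifespan. Alinhac [2], [3] proved that this bound is attained, under a nondegeneracy condition on the profile. With vorticity, the exact answer is known in a symmetric case.

ROTATIONALLY INVARIANT CASE (Alinhac [1]). *For rotationally invariant data, $\varepsilon T_\varepsilon^{1/2}\to\bar\tau$.*

For general data, Sideris [17] proved $T_\varepsilon\ge C^{-1}\varepsilon^{-1}$. The theory of the incompressible limit improves this by iterated logarithms (see [8]), and we know of no better lower bound. The upper bounds of Rammaha [14], which require a sign condition, are of order $\varepsilon^{-2}$. In three dimensions, shock formation from small data has recently been established in great generality ([12], [18]). Those are blowup results, whereas the main issue here is existence.

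The gap between $\varepsilon^{-1}$ and $\varepsilon^{-2}$ is due to the vortex left behind the pulse. It turns over in time $\varepsilon^{-1}$, so it turns over about $\varepsilon^{-1}$ times before the pulse breaks. Under rotational symmetry it is nearly steady. In general nothing is known about its motion, and the available bounds for $\nabla\omega$ grow like $\exp(e^{C\varepsilon t})$. One has to show that such a vortex, coupled to sound, does not produce a singularity before the pulse does.

We prove in this paper that it does not, so that the formula of [1] holds for all data.

## I. Results and method of proof

**1.** No assumption is made on $\rho^0,v^0$ beyond those of the introduction.

LIFESPAN THEOREM 1.1.1. *The lifespan of the solution of* (0.1) *satisfies*

$$\lim_{\varepsilon\to0}\varepsilon T_\varepsilon^{1/2}=\bar\tau\in(0,\infty].\tag{1.1.1}$$

The case $\bar\tau=\infty$ concerns slightly compressible flow. With incompressible data and Mach number $\varepsilon$, the flow stays smooth for more than $C/\varepsilon$ turnover times, whatever $C$, once $\varepsilon$ is small.

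To describe the solution, set

$$h=\frac{\rho^{\gamma-1}-1}{\gamma-1},\quad c^2=1+(\gamma-1)h,\quad D=\partial_t+v\cdot\nabla,\quad U=(h,v),$$

so that (0.1) becomes

$$Dh+c^2\operatorname{div}v=0,\qquad Dv+\nabla h=0.\tag{1.1.2}$$

Throughout the paper,

$$L=\varepsilon^{-5/6},\quad t_0=20L,\quad\ell=|\ln\varepsilon|^{1/2}.$$

STRUCTURE THEOREM 1.1.2. *Fix $\tau_1<\bar\tau$. For small $\varepsilon$ and $t_0\le t\le\tau_1^2\varepsilon^{-2}$:*

i) *$\varepsilon^{-1}r^{1/2}U-V(\sigma,\theta,\tau)(1,x/r)$ tends to $0$ with $\varepsilon$, uniformly for bounded $\sigma$;*

ii) *in the disc $r\le t-2L$,*

$$|\operatorname{div}v|\le C\varepsilon^2,\quad|\nabla\rho|\le C\ell\varepsilon^2,\quad\|D^kU\|_{L^2}\le\varepsilon^{1+11k/20}\quad(1\le k\le5).$$

We do not describe the singularity which appears at time $T_\varepsilon$, and we do not treat variable entropy.

**2.** The proof has four steps, which occupy parts II to V.

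*Step* 1: *The wave zone.* Near the cone $r=t$ the flow is irrotational, and the vector field method applies. We then cut off the pulse. What remains solves (1.1.2) with a very small source of mass.

*Step* 2: *Derivatives along the flow.* We differentiate only with $D$. Incompressible flows with bounded vorticity are smooth in this direction (Chemin [6]), and in Lagrangian variables the successive derivatives obey quadratic identities (as in [19]). The fifth derivative satisfies an acoustic system with one bad coefficient, the strain $S$ of the vortex.

*Step* 3: *The energy inequality.* This is the main step. The strain has size $\varepsilon$, which is too large on a time interval of length $\varepsilon^{-2}$. Moreover, it is controlled only in $BMO$, so even a term such as $|v||S|$ is unacceptable. Hence $S$ must be cancelled to all orders.

Along a sound ray, the frequency $\xi$ satisfies $\frac d{dt}\ln|\xi|\approx-S\xi\cdot\xi/|\xi|^2$. We construct functions $\alpha\approx1$ and $\beta\approx v$ for which $\alpha|\xi|+\beta\cdot\xi$ is almost conserved, and use a power of this quantity as a weight. The errors are commutators, which $BMO$ does control. Modified energies are a familiar device (see for instance [10]), and the construction of $(\alpha,\beta)$ is in the spirit of the Coulomb gauges of [15].

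*Step* 4: *Back to the lifespan.* Steps 1 to 3 give the lower bound. The upper bound is easier: we localize the convexity argument of Sideris [16] along a straight line, and contradict the Hopf–Lax inequality.

We write $|\cdot|_q$ for the norm of $L^q(\mathbf R^2)$. The constants in $\lesssim$ and $O$ may depend on the data, $\gamma$, $\tau_1$ and $q$, but not on $\varepsilon$ or $t$. We use without comment that $U=0$ for $r\ge t+M$.

## II. Step 1: The wave zone and reduction to an interior problem

**1.** *Vector fields.* Write (1.1.2) as

$$\partial_tU+(\operatorname{div}v,\nabla h)=\mathcal N(U,\nabla U),$$

with $\mathcal N$ bilinear. As in [17], let $\Gamma$ stand for $\partial_t$, $\partial_1$, $\partial_2$, $t\partial_t+x\cdot\nabla$, or the rotation $(h,v)\mapsto(\partial_\theta h,\partial_\theta v-v^\perp)$. Set $U^{[k]}=\sum_{|I|\le k}|\Gamma^IU|$.

The function $\Gamma^IU$ solves the same linear system. Its right-hand side is $\mathcal N(U,\nabla\Gamma^IU)$ plus a combination of terms

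$$\mathcal N(\Gamma^JU,\nabla\Gamma^{J'}U),\qquad|J|+|J'|\le|I|,\quad|J'|<|I|.\tag{2.1.1}$$

With the symmetrizer $\operatorname{diag}(c^{-2},1,1)$ and Sobolev's inequality, we obtain $E'\lesssim E^2$ for a norm $E$ equivalent to $|U^{[12]}|_2$. Since $\varepsilon t_0\to0$, it follows that $T_\varepsilon>t_0$ and that, for $t\le t_0$,

$$|U^{[12]}|_2\lesssim\varepsilon,\qquad|\Gamma^I(U-\varepsilon U^{lin})|_2\lesssim\varepsilon^2t_0=o(\varepsilon)\quad(|I|\le11).\tag{2.1.2}$$

Here $U^{lin}$ solves the linearized problem. For these times, $\omega$ is supported in $r\le M+1$.

The next lemma is a pointwise form of the estimates of [11].

LEMMA II.1. *Consider a point where $t\ge t_0/2$ and $tU^{[7]}\le B$. Assume that $r\le M+1$, or that $\omega$ vanishes near the point. Let $|I|+k\le12$.*

i) *If $|\sigma|\ge1$, then $|\partial_t^k\Gamma^IU|\le C_B|\sigma|^{-k}U^{[|I|+k]}$.*

ii) *If $r\ge t/2$, the bound in* i) *holds for all derivatives $\partial^k_{t,x}$. Moreover, for any $\sigma$, the radial derivatives of $h-v_r$, $v_\theta$ and $\partial_\theta v_\theta$ are bounded by $C_Bt^{-1}U^{[2]}$.*

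*Proof.* Let $W=(\eta,w)$ satisfy $\partial_tW+(\operatorname{div}w,\nabla\eta)=f$. We have

$$x\cdot\nabla w=x\operatorname{div}w+(\partial_\theta w)^\perp+x^\perp\operatorname{curl}w.$$

Suppose that $r\le M+1$ or $\operatorname{curl}w=0$. The expression of $(t\partial_t+x\cdot\nabla)W$ then shows that

$$x\cdot\nabla\eta-t\operatorname{div}w\quad\text{and}\quad x\operatorname{div}w-t\nabla\eta$$

are $O(W^{[1]}+t|f|)$. Therefore

$$t|\operatorname{div}w-\partial_r\eta|+|\sigma|\big(|\operatorname{div}w|+|\nabla\eta|+|\partial_tW|\big)\lesssim W^{[1]}+t|f|.$$

If $r\ge t/2$ and $\operatorname{curl}w=0$, the entries of $\nabla w$ in the polar frame are $O(t^{-1}W^{[1]})$, except for $\partial_rw_r=\operatorname{div}w+O(t^{-1}W^{[1]})$.

Taking for $W$ the function $U$ and its rotation gives the last assertion. For the others, take $W=\partial^k\Gamma^IU$ and argue by induction on $k$. In each term of $f$, one factor has order at most $7$, so $t|f|\le C_B|\sigma|^{-k}U^{[|I|+k+1]}$. □

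**2.** *The wave zone.* We consider domains

$$\Omega=\{t_0/2\le t<T_\varepsilon,\ \tau\le\tau_1,\ \sigma\ge g(\tau,\theta)\}$$

of two kinds.

(A) $\tau_1<\bar\tau$ and $g=-4L+L\tau/\tau_1$.

(B) $g$ is smooth and independent of $\varepsilon$, (0.2) has a smooth solution in $\{0\le\tau\le\tau_1,\ \sigma\ge g\}$, and $\partial_\tau g>(\gamma+1)V$ where $\sigma=g$.

Case (B) will serve only for the upper bound.

PROPOSITION II.2. *For small $\varepsilon$, we have $\omega=0$ in $\Omega$, and on each time slice $\Omega_t$*

$$\|U^{[12]}\|_{L^2(\Omega_t)}\lesssim\varepsilon,\qquad U^{[10]}\lesssim\varepsilon t^{-1/2}.\tag{2.2.1}$$

*For every fixed $\Lambda$, uniformly in $\Omega\cap\{\sigma\ge-\Lambda\}$,*

$$\varepsilon^{-1}r^{1/2}U-V\,(1,x/r)\to0.\tag{2.2.2}$$

*Proof.* a. Assume $\|U^{[12]}\|_{L^2(\Omega_t)}\le B\varepsilon$ up to some time. For $B$ large, this holds up to $t_0$. Sobolev's inequality in $(\sigma,\theta)$ gives $U^{[10]}\lesssim B\varepsilon t^{-1/2}$, hence $tU^{[10]}\lesssim B$.

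The lateral boundary moves with a speed close to $1$, so no particle enters $\Omega$. Thus $\omega=0$ there, and Lemma II.1 applies.

b. In this paragraph, $\sigma$ is bounded and the constants depend on $B$. Integrating from $\sigma=M$, we see that $h-v_r$, $v_\theta$ and $\partial_\theta v_\theta$ are $O(\varepsilon t^{-3/2})$. Add the equations for $h$ and $v_r$. For $w=r^{1/2}(h+v_r)/2\varepsilon$, this yields

$$(\partial_t+\partial_r)w+\tfrac12(\gamma+1)\varepsilon t^{-1/2}w\,\partial_rw=O(t^{-2}+\varepsilon t^{-3/2}).$$

This is (0.2), with a right-hand side whose time integral tends to $0$. At $t=t_0/2$, we have $w-V\to0$ by (2.1.2). Since $\partial_rw$ is bounded, Gronwall's lemma along the characteristics of $V$ gives (2.2.2).

c. For $\sigma\ge-\Lambda$, the left side of (2.2.2) is bounded in $C^{10}$ in the variables $(\ln t,\sigma,\theta)$. By interpolation, it tends to $0$ in $C^9$. The derivatives of $V$ with respect to $\tau\partial_\tau$, $\partial_\theta$ and $\langle\sigma\rangle\partial_\sigma$ are bounded. Hence, for small $\varepsilon$,

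$$U^{[7]}\le C_0\varepsilon t^{-1/2}\qquad(\sigma\ge-\Lambda),$$

with $C_0$ independent of $B$ and $\Lambda$.

For $\sigma\le-\Lambda$, Lemma II.1 gives a factor $C_B/\Lambda$ in $\nabla U$ and in each term (2.1.1). We choose $\Lambda$ large in terms of $B$. Then, in all of $\Omega$, the terms (2.1.1) are bounded by $C_1\varepsilon t^{-1/2}U^{[12]}$, and $|\nabla U|\le C_1\varepsilon t^{-1/2}$, with $C_1$ independent of $B$.

d. The lateral boundary is spacelike. In case (A), this is because $\partial_tg=L\varepsilon t^{-1/2}/2\tau_1$ is much larger than $B\varepsilon t^{-1/2}$. In case (B), by (2.2.2), the largest characteristic speed normal to the boundary is $1+\frac12\varepsilon t^{-1/2}((\gamma+1)V+o(1))$, while the boundary has normal speed $1+\frac12\varepsilon t^{-1/2}(\partial_\tau g+o(1))$.

The energy inequality in $\Omega$ now gives $\|U^{[12]}\|_{L^2(\Omega_t)}\le C\varepsilon e^{CC_1\tau_1}$, with $C$ independent of $B$. Taking $B$ larger than twice this constant closes the continuity argument. □

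**3.** *Removing the pulse.* Fix $\tau_1<\bar\tau$, and let $t\ge t_0$, $t<T_\varepsilon$, $\tau\le\tau_1$. For $\sigma\ge-3L$ we have

$$v=\nabla\phi,\qquad h=-\partial_t\phi-\tfrac12|\nabla\phi|^2,$$

with $\phi=0$ for $\sigma\ge M$. By Lemma II.1, (2.2.1) and integration in $r$, the derivatives $\partial^k_{t,x}\phi$, $0\le k\le10$, are $O(\varepsilon L^{1-k})$ in $L^2\cap L^\infty$ of the annulus $-3L\le\sigma\le-L$.

Let $\chi$ be smooth, with $\chi(s)=1$ for $s\le-2$ and $\chi(s)=0$ for $s\ge-1$. Replace $\phi$ by $\chi(\sigma/L)\phi$ in the two formulas above, and leave $U$ unchanged for $\sigma\le-2L$.

*Until the end of* V.1, *the letters $h,v,c,D$ refer to this modified flow.* It has the same vorticity as the original one, and satisfies

$$c^{-2}Dh+\operatorname{div}v=F,\qquad Dv+\nabla h=0.\tag{2.3.1}$$

The source $F$ is supported in $-2L\le\sigma\le-L$, where each derivative gains a factor $L^{-1}$. In particular,

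$$|\nabla^iD^jF|_2\lesssim\varepsilon L^{-i-j-1}\qquad(i+j\le5).\tag{2.3.2}$$

Set $h_k=D^kh$, $v_k=D^kv$ (with $h_0=h$, $v_0=v$). At $t=t_0$,

$$|h_k|_2+|v_k|_2+|\nabla h_{k-1}|_2\lesssim\varepsilon L^{-k}\qquad(1\le k\le5).\tag{2.3.3}$$

Indeed, by (2.1.2) and Lemma II.1 i), $\partial_t^i\nabla^jU$ is $O(\varepsilon L^{-i})$ in $L^2\cap L^\infty$ for $i+j\le7$. So $\partial_t$ gains a factor $L^{-1}$, and $v\cdot\nabla$ gains a factor $\varepsilon\le L^{-1}$. Finally, each term of $\nabla h_{k-1}$ contains a derivative of $\nabla h=-Dv$, which gains one more factor $L^{-1}$.

## III. Step 2: Derivatives along the flow

**1.** *Three identities.* We write $\nabla v$ for the matrix $(\partial_jv^i)$. Let $X(t,y)$ be the flow of $v$ and $J=\det\partial_yX$.

Differentiate $(\partial_yX)^Tv_1+\nabla_yh=0$ in time and return to the variable $x$. This gives

$$v_{k+1}+\nabla h_k=-\sum_{i=0}^{k-1}\binom k{i+1}(\nabla v_i)^Tv_{k-i}.\tag{3.1.1}$$

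Taking the curl, we find

$$\operatorname{curl}v_k=\sum_{i+j=k-1}\nabla v_i*\nabla v_j\qquad(k\ge1),\tag{3.1.2}$$

where $*$ denotes bilinear forms with constant coefficients.

Next, $J$ is quadratic in $\partial_yX$, and $DJ=J(F-c^{-2}h_1)$. Computing $J^{-1}D^{k+1}J$ in these two ways gives

$$\operatorname{div}v_k+\sum_{i+j=k-1}\binom{k+1}{i+1}\nabla v_i^1\wedge\nabla v_j^2=D^kF-c^{-2}h_{k+1}+p_k.\tag{3.1.3}$$

Here $p_k$ is a sum of products of at least two factors $h_j$ or $D^{j-1}F$, with $j\ge1$ and $\sum j=k+1$, multiplied by smooth functions of $h$. For $k\ge2$, the two terms of the sum with $i=0$ or $j=0$ add up to

$$(k+1)\big(\operatorname{div}v\,\operatorname{div}v_{k-1}-\operatorname{tr}(\nabla v\,\nabla v_{k-1})\big).\tag{3.1.4}$$

**2.** *The continuity hypothesis.* Let $\mu=\mu(t)$ be the least number $\ge\varepsilon^{3/5}$ such that, on $[t_0,t]$,

$$|h_k|_2+|v_k|_2+|\nabla h_{k-1}|_2\le\varepsilon\mu^k\qquad(1\le k\le5).$$

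By (2.3.3), $\mu(t_0)=\varepsilon^{3/5}$. In this part we assume

$$\mu\le\varepsilon^{11/20},\qquad|h|_\infty\le\varepsilon^{1/2}\ \text{ on }[t_0,t].\tag{3.2.1}$$

We will often use that $\varepsilon^3\le\mu^5$ and $\ell\mu^2\le\varepsilon$. The original flow conserves energy and transports $\omega/\rho$, so

$$|h|_2+|v|_2+|\omega|_1+|\omega|_\infty\lesssim\varepsilon.$$

Let $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$. Let $Q=(\mathcal R_{ij})$ be the projection on gradients, and $P=I-Q$. We set

$$u=Pv,\qquad A=\nabla u,\qquad S=\tfrac12(A+A^T),\qquad K=\nabla(\Delta-\varepsilon^2)^{-1}.$$

The kernel of $K$ is $O(|x|^{-1}e^{-\varepsilon|x|/2})$, and its gradient is $O(|x|^{-2})$. The part of the kernel in $|x|<1$ is bounded in $L^p$ for each $p<2$. The part in $|x|>1$ has $L^2$ norm $O(\ell)$, as in [5]. Hence

$$|b\,Kf|_q\lesssim\ell(|b|_q+|b|_{2q})|f|_2\qquad(2\le q<\infty).\tag{3.2.2}$$

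Note also that

$$\varepsilon^2(\Delta-\varepsilon^2)^{-1}:L^2\to L^\infty\quad\text{has norm }O(\varepsilon).\tag{3.2.3}$$

We say that $f$ *has order* $k$ if $|f|_2\lesssim\varepsilon\mu^k$ and $|\nabla f|_2\lesssim\varepsilon\mu^{k+1}$. Thus $h_k$ has order $k$ and $D^kF$ has order $k+1$, for $0\le k\le4$.

If $f$ has order $k$, then $|f|_q\lesssim\varepsilon\mu^{k+1-2/q}$ for $2\le q<\infty$, by the Gagliardo–Nirenberg inequality. Also $f=K\cdot\nabla f-\varepsilon^2(\Delta-\varepsilon^2)^{-1}f$. So, if $f'$ has order $k'$,

$$|ff'|_q\lesssim\varepsilon^2\mu^{k+k'+1},\qquad|bf|_q\lesssim\ell\varepsilon\mu^{k+1}(|b|_q+|b|_{2q}).\tag{3.2.4}$$

The first bound extends to more factors, the orders being added.

LEMMA III.2. *Assume* (3.2.1), *and let $2\le q<\infty$.*

i) *For $0\le j\le3$, $\nabla v_j=a_j+b_j$, where $a_j$ has order $j+1$ and $|b_j|_q\lesssim\varepsilon^{j+1}$.*

ii) *For $2\le k\le4$, $v_k$ has order $k$. Moreover $|v_1|_\infty\lesssim\ell\varepsilon^2$.*

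iii) *For $1\le k\le4$, $|v_{k+1}+\nabla h_k|_q\lesssim\ell\varepsilon^2(\mu^{k+1}+\varepsilon^k)$.*

iv) *$|h_1|_\infty\lesssim\varepsilon^2$ and, for $1<p<\infty$,*

$$\begin{gathered}|A|_p+|A|_{BMO}+|A-S|_\infty+|v|_{C^{3/4}}+|c-1|_{C^{3/4}}\lesssim\varepsilon,\\ |DA|_p+|\nabla v-A|_\infty+|Dc|_\infty\lesssim\varepsilon^2,\qquad|\nabla c|_\infty\lesssim\ell\varepsilon^2.\end{gathered}\tag{H}$$

*Proof.* a. The first three bounds of (H) follow from the bounds on $\omega$ and the Calderón–Zygmund theorem.

Set $a_j=\mathcal R(D^jF-h_{j+1})$. Then $b_0=A+\mathcal R((1-c^{-2})h_1)$ satisfies i). Whenever i) is known for the indices $i$ and $j$, (3.2.4) gives, with $n=\min(i,j)$,

$$|\nabla v_i*\nabla v_j|_q\lesssim\varepsilon^{i+j+2}+\ell\varepsilon^{n+2}\mu^{i+j+2-n}+\varepsilon^2\mu^{i+j+3}.\tag{3.2.5}$$

This is $O(\varepsilon^{i+j+2})$ when $i+j\le2$. For $j\le3$, the terms $p_j$ and $(1-c^{-2})h_{j+1}$ are $O(\varepsilon^2\mu^{j+2})=O(\varepsilon^{j+1})$ in $L^q$. So i) follows by induction from (3.1.2), (3.1.3) and the div-curl estimate.

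b. For $k=2,3$, i) gives $|\nabla v_k|_2\lesssim\varepsilon\mu^{k+1}$, because $\varepsilon^k\le\mu^{k+1}$. For $k=4$, the same bound follows from (3.1.2), (3.1.3) and (3.2.5) with $i+j=3$.

Next, $|\nabla v_1|_q\lesssim\varepsilon^2$. The decomposition of $v_1$ by means of $K$ used before (3.2.4) then gives $|v_1|_\infty\lesssim\ell\varepsilon^2$. This proves ii).

c. For $i\le3$ and $2\le j\le4$, we now have

$$|\nabla v_i*v_j|_q\lesssim\ell\varepsilon^{i+2}\mu^{j+1}+\varepsilon^2\mu^{i+j+2},\qquad|\nabla v_i*v_1|_q\lesssim\ell\varepsilon^2(\varepsilon^{i+1}+\varepsilon\mu^{i+1}).\tag{3.2.6}$$

Inserting this in (3.1.1) gives iii).

d. By ii) and iii), $|\nabla h_1|_4\lesssim\varepsilon\mu^{5/2}$. Also $\nabla h=-v_1$. So $h_1$ and $\operatorname{div}v=F-c^{-2}h_1$ are $O(\varepsilon\mu^{3/2})$ in $L^4$, and their gradients are $O(\varepsilon\mu^{5/2})$ in $L^4$. The same holds for $\nabla v-A=\mathcal R\operatorname{div}v$. All three are therefore $O(\varepsilon\mu^2)=O(\varepsilon^2)$ in $L^\infty$. The bounds on $c$ and $v$ follow by interpolation with the $L^2$ norms.

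Finally, $D\omega=-\omega\operatorname{div}v$. So the divergence and curl of $Du$ are sums of terms $\nabla v*A$, which are $O(\varepsilon^2)$ in $L^p$. Since $DA=\nabla Du-A\nabla v$, the proof is complete. □

**3.** *The equation for the fifth derivative.* We will use two formulas. For any vector fields $b,w$, and any gradient $G$,

$$Q(b\cdot\nabla w-b\operatorname{div}w)=Q\big((\nabla b)w-w\operatorname{div}b\big),\qquad b\cdot\nabla G=\nabla(b\cdot G)-(\nabla b)^TG.\tag{3.3.1}$$

In the first, the difference of the two arguments of $Q$ is divergence free. By (H), it follows that

$$Q(v\cdot\nabla Pw)=QAPw,\qquad P(v\cdot\nabla G)=-PA^TG,\tag{3.3.2}$$

up to operators of norm $O(\varepsilon^2)$ on $L^2$.

Let $\mathcal H$ be the real Hilbert space of pairs $z=(\eta,G)\in L^2$ with $G=QG$. Define

$$\mathcal Dz=\big(D\eta+c\operatorname{div}G,\ QDG+\nabla(c\eta)\big),\qquad\mathcal S_1z=(0,QSG).$$

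PROPOSITION III.3. *Under* (3.2.1), *the pair $z=(\eta,G)=(h_5/c,\ Q(v_5-6Av_4))$ satisfies $|v_5-G|_2\lesssim\ell\varepsilon^2\mu^5$ and*

$$\mathcal Dz+11\,\mathcal S_1z=\mathcal Wz+f,\qquad|f|_2\lesssim\ell\varepsilon^3\mu^5,\tag{3.3.3}$$

*where $\mathcal W$ is skew-adjoint on $\mathcal H$, with norm $O(\varepsilon)$.*

*Proof.* Call a term *good* if its $L^2$ norm is $O(\ell\varepsilon^3\mu^5)$. Set $w=v_5-6Av_4$. By (3.2.4) and Lemma III.2 iii), $Av_4$ and $Pv_5$ are $O(\ell\varepsilon^2\mu^5)$ in $L^2\cap L^4$. So the same is true of $v_5-G$ and $Pw$, and their products with $A$ are good.

a. Take $k=5$ in (3.1.3). The following terms are good:

- the products with $i,j\ge1$, by (3.2.5);
- $D^5F$, by (2.3.2), since $\varepsilon L^{-6}=\varepsilon^6$;
- $p_5$, by (3.2.4), or, for the terms containing $h_5$, because $|h_1|_\infty+|F|_\infty\lesssim\varepsilon^2$.

By (H), the expression (3.1.4) equals $-6\operatorname{tr}(A\nabla v_4)$ up to good terms. Since $\operatorname{div}u=0$, we have $\operatorname{tr}(A\nabla v_4)=\operatorname{div}(Av_4)$. Thus $c^{-2}Dh_5+\operatorname{div}w$ is good, and so is $D\eta+c\operatorname{div}G$.

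b. Take $k=5$ in (3.1.1). The terms with $i=1,2,3$ are good by (3.2.6). The term with $i=4$ is good because $|\nabla v_4|_2|v_1|_\infty\lesssim\ell\varepsilon^3\mu^5$. The term $(DA)v_4$ is good by (3.2.4) and (H). Hence

$$Dw+\nabla h_5+(5A^T+6A)G$$

is good. Apply $Q$, and use (3.3.2) to discard $Q(v\cdot\nabla Pw)$. Since $5A^T+6A=11S+(A-S)$, we obtain (3.3.3) with $\mathcal Wz=(0,-Q(A-S)G)$. □

## IV. Step 3: The energy inequality

In this part we use only (H), together with $u=Pv$. All coefficients are smooth, so the computations are legitimate, but only the bounds (H) enter the constants.

**1.** *Negligible operators.* We call an operator *negligible* if its norm on $L^2$ is $O(\ell\varepsilon^2)$. For operators on $\mathcal H$, we write $\mathcal T\equiv\mathcal T'$ if $\mathcal T-\mathcal T'$ is the sum of a negligible operator and of a skew-adjoint operator of norm $O(\varepsilon)$. This relation is preserved when both sides are multiplied, on the left or on the right, by an operator $I+O(\ell\varepsilon)$.

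We use two commutator estimates. The first is the theorem of Coifman, Rochberg and Weiss [7]: $[b,\mathcal R_{ij}]$ is bounded on $L^2$, with norm at most $C|b|_{BMO}$.

The second is elementary. The function $|x|^{-2}\min(1,|x|^{3/4})$ belongs to $L^{4/3}$. By Young's inequality, any operator whose kernel is $O(\varepsilon|x-y|^{-2}\min(1,|x-y|^{3/4}))$ maps

$$L^{4/3}\to L^2,\qquad L^2\to L^4,\qquad L^4\to L^\infty,\qquad\text{with norm }O(\varepsilon).\tag{4.1.1}$$

This applies to $[b,\mathcal R_{ij}]$ when $|b|_{C^{3/4}}\lesssim\varepsilon$. It also applies to convolution with a kernel $k$ such that $\nabla k=O(|x|^{-2})$, through the formula

$$[D,k\star]f=\int(v(x)-v(y))\cdot\nabla k(x-y)f(y)\,dy+k\star(f\operatorname{div}v).\tag{4.1.2}$$

LEMMA IV.1. *Consider a product whose factors are operators $\mathcal R_{ij}$, exactly one entry of $A$, and at least one function $b$ with $|b|_{C^{3/4}}\lesssim\varepsilon$. Changing the order of the factors modifies it by a negligible operator.*

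*Proof.* Exchanging $A$ and $\mathcal R_{ij}$ produces an operator of norm $O(\varepsilon)$ by [7], and the factor $b$ gives a second $\varepsilon$.

Exchanging $b$ and $\mathcal R_{ij}$ produces an operator satisfying (4.1.1). The factor $A$ maps $L^4\to L^2$ and $L^2\to L^{4/3}$ with norm $O(\varepsilon)$. So the product is negligible, on whichever side $A$ stands. □

**2.** *The weight.*

LEMMA IV.2. *There exist a function $\alpha$ and a vector field $\beta$ such that $\alpha-1$ and $\beta$ are $O(\varepsilon)$ in $C^{3/4}$, their gradients are $O(\varepsilon)$ in $L^p$ for $1<p<\infty$, and, in $L^\infty$,*

$$c\nabla\alpha=A^T\beta+O(\varepsilon^2),\qquad c\nabla\beta=\alpha A+O(\varepsilon^2),\qquad D\alpha,\ D\beta=O(\varepsilon^2).\tag{4.2.1}$$

*Proof.* a. For $Y=(\alpha,\beta^1,\beta^2)$, consider the triple of vector fields

$$\mathcal BY=c^{-1}\big(\beta^1\nabla u^1+\beta^2\nabla u^2,\ \alpha\nabla u^1,\ \alpha\nabla u^2\big).$$

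The operator $\Delta^{-1}\operatorname{div}$ is convolution with $x/2\pi|x|^2$, and maps $L^{4/3}\cap L^4$ to $L^\infty$. So the equation

$$Y=(1,0,0)+\Delta^{-1}\operatorname{div}(\mathcal BY)$$

is solved in $L^\infty$ by contraction, and $Y-(1,0,0)=O(\varepsilon)$. Moreover $\nabla Y=Q\mathcal BY$ is $O(\varepsilon)$ in $L^p$. The case $p=8$ gives the Hölder bound.

b. We have $\nabla Y-\mathcal BY=-\nabla^\perp\Delta^{-1}\operatorname{curl}(\mathcal BY)$. The curl contains no second derivative of $u$: it is a sum of terms $\nabla(Y/c)\wedge\nabla u^i$. It is therefore $O(\varepsilon^2)$ in $L^{4/3}\cap L^4$, and $\nabla Y-\mathcal BY=O(\varepsilon^2)$ in $L^\infty$.

c. By (H), $D(\mathcal BY)$ is $O(\varepsilon^2+\varepsilon|DY|_\infty)$ in $L^{4/3}\cap L^4$. Apply $D$ to the equation for $Y$, and use (4.1.2) and (4.1.1). This gives $|DY|_\infty\lesssim\varepsilon^2+\varepsilon|DY|_\infty$. □

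**3.** *Commutators with $\mathcal D$.* For $\zeta=1$ or $\zeta=\alpha$, define on $\mathcal H$

$$\mathcal K_\zeta z=\big(0,\ Q(\zeta c^{-1}AK\eta)\big),\qquad\mathcal M_0z=\big(\alpha\eta+\beta\cdot G,\ Q(\alpha G+\beta\eta)\big),\qquad\mathcal M=\mathcal M_0+\mathcal K_\alpha.$$

By (3.2.2), $\mathcal K_\zeta=O(\ell\varepsilon)$ and $\mathcal M=I+O(\ell\varepsilon)$. We also set, with $S:\mathcal R=\sum S_{ij}\mathcal R_{ij}$,

$$\mathcal S_2z=(S:\mathcal R\eta,\ 0),\qquad\mathcal S=\mathcal S_1+\mathcal S_2.$$

By [7], $\mathcal S-\mathcal S^*$ has norm $O(\varepsilon)$.

LEMMA IV.3. *The operators $\mathcal S\mathcal K_\zeta$, $\mathcal K_\zeta\mathcal S$ and $[\mathcal S,\mathcal M]$ are negligible, and*

$$[\mathcal D,\mathcal K_1]\equiv\mathcal S_2-\mathcal S_1,\qquad[\mathcal D,\mathcal M]\equiv\mathcal S\mathcal M.$$

*Proof.* We write $\simeq$ for equality up to a negligible operator applied to $z$.

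a. By (3.2.2), $\mathcal K_\zeta$ maps $L^2$ to $L^4$ with norm $O(\ell\varepsilon)$, so $\mathcal S\mathcal K_\zeta$ is negligible. Next, $\mathcal S$ maps $L^2$ to $L^{4/3}$ with norm $O(\varepsilon)$, and $K$ is uniformly bounded from $L^{4/3}$ to $L^4$ (Hardy–Littlewood–Sobolev). So $\mathcal K_\zeta\mathcal S$ is negligible.

b. Let $Z=\zeta c^{-1}AK\eta$. The first component of $[\mathcal D,\mathcal K_\zeta]z$ is $c\operatorname{div}Z$. The term containing $\nabla(\zeta/c)$ is negligible by (3.2.2). Using $\operatorname{div}u=0$ and (3.2.3), we get

$$c\operatorname{div}Z\simeq\zeta\,S:\mathcal R\eta.$$

The second component is

$$QDZ-Q(v\cdot\nabla PZ)-Q\big(\zeta c^{-1}AK(D\eta+c\operatorname{div}G)\big).$$

The middle term is negligible, by (3.3.2) and the $L^4$ bound on $Z$. In $DZ$, the term $D(\zeta c^{-1}A)K\eta$ is negligible by (3.2.2). The term containing $A[D,K]\eta$ is negligible by (4.1.2), (4.1.1) and (3.2.2).

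There remains $-Q(\zeta c^{-1}AK(c\operatorname{div}G))$. Since $c\operatorname{div}G=\operatorname{div}(cG)-\nabla c\cdot G$, the estimates (3.2.2), (3.2.3) and Lemma IV.1 give

$$AK(c\operatorname{div}G)\simeq AQ(cG)\simeq cAG.$$

Hence

$$[\mathcal D,\mathcal K_\zeta]z\simeq\big(\zeta\,S:\mathcal R\eta,\ -Q(\zeta SG)\big)-\big(0,\ Q\zeta(A-S)G\big).\tag{4.3.1}$$

The last operator is skew-adjoint, of norm $O(\varepsilon)$. For $\zeta=1$, this is the first relation of the lemma.

c. We split $\mathcal D$ into its transport part $(D\eta,QDG)$ and its acoustic part $(c\operatorname{div}G,\nabla(c\eta))$.

Set $b=c\beta$. By (3.3.1), the commutator of the acoustic part with $\mathcal M_0$ is exactly

$$\Big(c\nabla\alpha\cdot G+c\eta\operatorname{div}\beta-\eta\,\beta\cdot\nabla c,\ \ Q\big(c\eta\nabla\alpha+(\nabla b+\nabla b^T-\operatorname{div}b)G\big)\Big).$$

By (4.2.1), and because $\operatorname{tr}A=0$ and $(A-S)\beta=O(\varepsilon^2)$, this is

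$$\simeq\big(\beta\cdot SG,\ Q(\eta S\beta+2\alpha SG)\big).$$

The commutator of the transport part with $\mathcal M_0$ consists of terms in $D\alpha$, $D\beta$, which are negligible, and of

$$\Big(\beta\cdot P(v\cdot\nabla G),\ \ -Q\big(v\cdot\nabla P(\alpha G+\beta\eta)\big)+Q\big(\alpha P(v\cdot\nabla G)\big)\Big).$$

We use (3.3.2). Since $PG=0$ and $QP=0$, we may replace $\alpha$ by $\alpha-1$ here, and Lemma IV.1 shows that both terms in $\alpha$ are negligible. What is left is

$$\simeq-\big(\beta\cdot PSG,\ QSP(\beta\eta)\big).$$

Adding the two commutators and (4.3.1) with $\zeta=\alpha$, we obtain $[\mathcal D,\mathcal M]\equiv\mathcal T$, where

$$\mathcal Tz=\big(\alpha\,S:\mathcal R\eta+\beta\cdot QSG,\ \ Q(\alpha SG)+QSQ(\beta\eta)\big).$$

d. The operators $\mathcal T$, $\mathcal S\mathcal M_0$ and $\mathcal M_0\mathcal S$ are linear in $(\alpha,\beta)$, and all three equal $\mathcal S$ for $(\alpha,\beta)=(1,0)$. Every term of their differences from $\mathcal S$ thus contains a factor $\alpha-1$ or $\beta$.

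By Lemma IV.1, in such terms we may move all the functions to the left of the Fourier multipliers. It is then enough to compare symbols, replacing $\mathcal R_{ij}$ by $n_in_j$, where $n=\xi/|\xi|$, and $G$ by $gn$. On $(\eta,g)$, all three operators have the symbol

$$(Sn\cdot n)\begin{pmatrix}\alpha&\beta\cdot n\\\beta\cdot n&\alpha\end{pmatrix}.$$

So they differ by negligible operators. Together with a, this proves the remaining assertions. □

**4.** *The inequality.*

PROPOSITION IV.4. *Assume* (H). *Let $m$ be a fixed positive integer, and let $z$ be a smooth solution of*

$$\mathcal Dz+m\mathcal S_1z=\mathcal Wz+f,\qquad\mathcal W\equiv0.$$

*Set $z'=z-\frac m2\mathcal K_1z$ and $E=\langle\mathcal M^mz',z'\rangle$. Then $E=(1+O(\ell\varepsilon))|z|_2^2$, and*

$$|E'(t)|\lesssim\ell\varepsilon^2|z|_2^2+|f|_2|z|_2.\tag{4.4.1}$$

*Proof.* a. We have $\mathcal K_1\mathcal S_1=0$, and $\mathcal K_1\mathcal W$ is negligible. Lemma IV.3 therefore gives

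$$\mathcal Dz'=-\tfrac m2\mathcal Sz'+\mathcal W'z'+f',\qquad\mathcal W'\equiv0,\quad|f'|_2\lesssim|f|_2.$$

Again by Lemma IV.3,

$$[\mathcal D,\mathcal M^m]=\sum_{i+j=m-1}\mathcal M^i[\mathcal D,\mathcal M]\mathcal M^j\equiv m\mathcal S\mathcal M^m.$$

Hence

$$\mathcal D\mathcal M^mz'=\tfrac m2\mathcal S\mathcal M^mz'+\mathcal W''z'+\mathcal M^mf',\qquad\mathcal W''\equiv0.$$

b. The acoustic part of $\mathcal D$ is skew-adjoint, and $\operatorname{div}v=O(\varepsilon^2)$. Consequently

$$E'=\langle\mathcal D\mathcal M^mz',z'\rangle+\langle\mathcal M^mz',\mathcal Dz'\rangle+O(\varepsilon^2|z|_2^2).$$

The terms in $\mathcal S$ add up to $\frac m2\langle(\mathcal S-\mathcal S^*)\mathcal M^mz',z'\rangle$, and $\mathcal S-\mathcal S^*\equiv0$. So, apart from the terms in $f'$, the derivative $E'$ is the quadratic form of an operator $\equiv0$. Such a form is $O(\ell\varepsilon^2|z|_2^2)$. □

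## V. Step 4: Back to the lifespan

**1.** *The lower bound.* Fix $\tau_1<\bar\tau$, and assume (3.2.1) up to a time $t<T_\varepsilon$ with $\tau\le\tau_1$.

a. Set $e_k=|h_k|_2+|v_k|_2$, and define $\nu=\nu(t)$ by

$$\varepsilon\nu^5=\varepsilon^4+\sup_{[t_0,t]}e_5.$$

We claim that $\mu\lesssim\nu$.

In Lagrangian variables, $D$ is the time derivative. The Jacobian from $t_0$ is bounded above and below, because $\operatorname{div}v=O(\varepsilon^2)$. We know that $e_0\lesssim\varepsilon$ and $e_5\le\varepsilon\nu^5$. The interpolation inequality for derivatives, on time intervals of length $1/\nu$, gives $e_k\lesssim\varepsilon\nu^k$ at all times later than $t_0+1/\nu$. At earlier times, the same bound follows from Taylor's formula and (2.3.3).

By Lemma III.2 iii) and $\nabla h=-v_1$, we have $|\nabla h_{k-1}|_2\le e_k+o(\varepsilon\mu^k)$. So

$$e_k+|\nabla h_{k-1}|_2\le C\varepsilon\nu^k+\tfrac12\varepsilon\mu^k\qquad(1\le k\le5),$$

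and the claim follows from the definition of $\mu$.

b. Propositions III.3 and IV.4, with $m=11$, give

$$|E'|\lesssim\ell\varepsilon^2(\varepsilon\mu^5)^2,\qquad E(t_0)\lesssim\varepsilon^8,\qquad e_5\lesssim E^{1/2}+\ell\varepsilon^2\mu^5.$$

Together with a, this yields

$$\mu(t)^{10}\lesssim\varepsilon^6+\ell\varepsilon^2\int_{t_0}^t\mu(s)^{10}ds.$$

Since $\varepsilon^2t\le\tau_1^2$, we conclude that

$$\mu\lesssim\varepsilon^{3/5}e^{C\ell}=\varepsilon^{3/5-o(1)}.$$

Also $|h|_\infty\lesssim\varepsilon$, by (H). For small $\varepsilon$, both inequalities of (3.2.1) are strictly improved. They therefore hold as long as $t<T_\varepsilon$ and $\tau\le\tau_1$.

c. We return to the original solution. It coincides with the modified one for $\sigma\le-2L$, and is controlled by Proposition II.2 elsewhere. So $h$ is small, and $\nabla h$, $\operatorname{div}v$, $\omega$ are bounded in the whole plane. The logarithmic inequality of [4] gives

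$$|\nabla v|_\infty\lesssim\ln(e+\|U\|_{H^3}).$$

The usual energy inequality then bounds $\|U\|_{H^3}$ by a double exponential of $t$, and the solution can be continued.

Hence $T_\varepsilon>\tau_1^2\varepsilon^{-2}$ for small $\varepsilon$. This proves the lower bound in (1.1.1). Theorem 1.1.2 follows from (2.2.2), (3.2.1) and (H).

**2.** *The upper bound.* Set $\lambda=\gamma+1$. Suppose that $T_\varepsilon>\tau_1^2\varepsilon^{-2}$ for some $\tau_1>\bar\tau$, along a sequence $\varepsilon\to0$.

a. Choose $\theta_0$ such that $1+\lambda\tau_1\partial_sR(s,\theta_0)$ takes negative values. By Sard's theorem, after decreasing $\tau_1$ slightly, its zeros are simple. Let $s_0$ be the largest one, and put

$$W_0(s)=-\int_s^\infty R(s',\theta_0)\,ds',\qquad\Phi(s)=\tfrac12s^2+\lambda\tau_1W_0(s).$$

Then $\Phi''>0$ to the right of $s_0$, and $\Phi''<0$ just to its left. So there exist $s_2<s_0<s_1$ such that $\Phi(s_2)$ lies strictly below the tangent to $\Phi$ at $s_1$. With $\sigma_1=\Phi'(s_1)$, this reads

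$$W_0(s_2)+\frac{(\sigma_1-s_2)^2}{2\lambda\tau_1}<W_0(s_1)+\frac{(\sigma_1-s_1)^2}{2\lambda\tau_1}.\tag{5.2.1}$$

Choose a smooth function $\tilde s(\theta)$, with $s_0<\tilde s(\theta_0)<s_1$, such that $1+\lambda\tau_1\partial_sR>0$ for $s\ge\tilde s(\theta)$. It suffices to take $\tilde s\ge M$ outside a small neighbourhood of $\theta_0$. For a small $\delta>0$, let $g(\tau,\theta)$ be the position at time $\tau$ of the characteristic of (0.2) issued from $\tilde s(\theta)+\delta\tau$.

We are then in case (B) of Proposition II.2, and $\sigma_1>g(\tau_1,\theta_0)$. Set $W=-\int_\sigma^\infty V\,d\sigma'$. Since $\partial_\tau W+\frac\lambda2(\partial_\sigma W)^2=0$, the right side of (5.2.1) equals $W(\sigma_1,\theta_0,\tau_1)$.

b. Put $\varrho=\rho-1$, $m=\rho v$ and $\Pi=(\rho^\gamma-1)/\gamma-\varrho\ge0$. Then (0.1) reads

$$\partial_t\varrho+\operatorname{div}m=0,\qquad\partial_tm+\nabla\varrho+\operatorname{div}\Theta=0,\qquad\Theta=m\otimes m/\rho+\Pi I.$$

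Conservation of energy gives $\int|\Theta|\,dx\lesssim\varepsilon^2$.

Fix a small $\tau_0>0$ and consider $\tau_0\le\tau\le\tau_1$, so that $\dot\tau=d\tau/dt$ is of order $1/t$. Since $|\varrho|\lesssim\Pi^{1/2}+\Pi$, the integral of $|\varrho|+|m|$ over an annulus where $\sigma$ is bounded is $O(\varepsilon t^{1/2})$.

Let $b=(\sigma_1-s_2)/\tau_1$ and $\kappa=-4b/\lambda$. Let

$$Z=Z_1(\sigma-s_2-b\tau)\,Z_2(\theta-\theta_0),$$

where $Z_1''$ and $Z_2$ are nonnegative bump functions of integral $1$, supported close to $0$, and $Z_1$ vanishes on the left. Define

$$\varphi=r^{-1/2}Z,\qquad\psi=-\partial_t\varphi+\kappa\dot\tau r^{-1/2}Z_\sigma,\qquad\mathcal I(t)=\int(\psi\varrho+m\cdot\nabla\varphi)\,dx.$$

The equations give

$$\mathcal I'=\int\big(\varrho(\partial_t\psi+\Delta\varphi)+m\cdot\nabla(\psi+\partial_t\varphi)+\Theta:\nabla^2\varphi\big)dx.$$

Expanding the derivatives of the test functions, we find

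$$\mathcal I'=\int r^{-1/2}Z_{\sigma\sigma}\Big[\frac{m_r^2}\rho+\kappa\dot\tau m_r+\Pi-(2b+\kappa)\dot\tau\varrho\Big]dx+O(\varepsilon t^{-2}+\varepsilon^2t^{-3/2}).$$

Minimize the bracket first in $m_r$, then in $\rho>0$. Since $\Pi$ is convex and $\Pi''(1)=\gamma-1$, the bracket is at least

$$-\dot\tau^2\Big(\frac{\kappa^2}4+\frac{(2b+\kappa)^2}{2(\gamma-1)}+o(1)\Big)=-\dot\tau^2\Big(\frac{2b^2}\lambda+o(1)\Big).$$

Also $\int r^{-1/2}Z_{\sigma\sigma}\,dx=t^{1/2}(1+o(1))$ and $\dot\tau t^{1/2}=\varepsilon/2$. So $\mathcal I$ decreases by at most $\varepsilon\big(b^2(\tau_1-\tau_0)/\lambda+o(1)\big)$ between $\tau_0$ and $\tau_1$.

c. At $\tau=\tau_0$, (2.2.2) holds on the support of $Z$ by case (A). At $\tau=\tau_1$, it holds there by case (B). At both times,

$$\varepsilon^{-1}\mathcal I\to2\iint Z_\sigma V\,d\sigma\,d\theta=-2\iint Z_{\sigma\sigma}W\,d\sigma\,d\theta.$$

Let $\varepsilon\to0$. Then let the bump functions concentrate, and let $\tau_0\to0$. We obtain

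$$W(\sigma_1,\theta_0,\tau_1)\le W_0(s_2)+\frac{b^2\tau_1}{2\lambda},$$

which contradicts (5.2.1). This completes the proof of Theorem 1.1.1. □
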